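\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathscr O}
\newcommand{\DD}{\mathscr D}
\newcommand{\WW}{\mathscr W}
\newcommand{\BB}{\mathscr B}
\newcommand{\Sr}{\mathscr S}
\newcommand{\y}{\mathsf y}
\newcommand{\n}{\mathsf n}
\newcommand{\e}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Exit rates of the kinetic Langevin process]{Eyring--Kramers exit rates for the killed kinetic Langevin process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the kinetic Langevin process at low temperature, killed when its position leaves a bounded metastable domain and started from its quasi-stationary distribution. We obtain the sharp asymptotics of the principal eigenvalue and of the exit rates through the saddle points on the boundary, including those which are not the lowest. An Eyring--Kramers law holds at a saddle point when the noiseless trajectory issued from it settles in the well without touching the boundary. When this trajectory leaves the closed domain, even the Arrhenius exponent is wrong. The prefactor contains a transmission coefficient which lies strictly between that of Kramers and that of transition state theory. The Kramers--Langer formula is recovered by counting only the exits after which the process moves away on the outer side. The potential is only $\mathcal C^2$, it may have many wells, and the boundary is arbitrary away from the exit points under consideration.
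\end{abstract}

\maketitle
\noindent{\it AMS 2010 Subject classifications.} 60J60, 60F10, 47D08, 35Q84, 82C31.\\
{\it Key words.} Kinetic Langevin, killed semigroups, quasi-stationary distributions, metastability, Eyring--Kramers law, transition state theory.

\section{Setting and results}

\subsection{The killed semigroup and its exit rates}

\subsubsection{Purpose of this work}
Guillin, Lu, Nectoux and Wu \cite{GLNW} prove that killed Feynman--Kac semigroups converge exponentially fast to a quasi-stationary distribution (q.s.d.), with no regularity condition on the domain. Their third model is the kinetic Langevin process killed outside $\OO\times\R^d$. The q.s.d.\ of this model matters because of metastability. Started from the q.s.d., the process leaves $\OO$ as a jump Markov process would, so that each part of $\partial\OO$ has an exit rate. Kinetic Monte Carlo and accelerated dynamics algorithms rest on this fact \cite{LBLLP}, and in practice the rates are often replaced by Eyring--Kramers formulas.

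This replacement was justified for the overdamped Langevin process in \cite{DLLN19,LLN}. Here we treat the kinetic process, which is the one used in molecular dynamics. The answer differs from the overdamped one in two respects: the prefactor is not given by the usual formulas, and inertia can destroy the law at the higher saddle points.

The model and the assumptions are introduced in this section. The main results, Theorems \ref{th.scale}--\ref{th.kappa}, are stated in Section \ref{sec.MR} and compared with the literature in Section \ref{sec.RR}. They are proved in Section \ref{sec.proof}. The appendix checks the assumptions for basins of attraction.

\subsubsection{The model}
Let $d\ge1$ and let $\OO$ be a bounded domain (a non-empty connected open set) of $\R^d$. Let $V$ be $\mathcal C^2$ near $\overline\OO$. Only its values near $\overline\OO$ matter, so we assume that
$$V\in\mathcal C^2(\R^d),\qquad V(x)=|x|^2\text{ for large }|x|,\qquad \min_{\overline\OO}V=0 .$$
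The friction $\gamma>0$ is fixed and the temperature $h\in(0,1]$ tends to $0$. The process $Y_t=(x_t,v_t)$ solves
\begin{equation}\label{eq.L}
dx_t=v_t\,dt,\qquad dv_t=-\nabla V(x_t)\,dt-\gamma v_t\,dt+\sqrt{2\gamma h}\,dB_t .
\end{equation}
Its semigroup is $P_t$. We set $\DD=\OO\times\R^d$, $\tau=\inf\{t>0:x_t\notin\OO\}$ and
$$Q_tf(\y)=\EE_\y[f(Y_t)\one_{t<\tau}],\qquad \y\in\DD .$$
Up to a scaling, this is the third model of \cite{GLNW} with a Schr\"odinger potential vanishing on $\OO$.

\subsubsection{Notation}
For $\y=(x,v)$ we write $\bar\y=(x,-v)$, $\bar f(\y)=f(\bar\y)$ and $H(\y)=V(x)+|v|^2/2$. The flow of \eqref{eq.L} for $h=0$ is $\Phi_t$, and an \emph{orbit} is a trajectory of this flow. Along orbits, $\dot H=-\gamma|v|^2$. The Gibbs measure is the finite measure on $\R^{2d}$ given by
$$\mu(d\y)=Z_h^{-1}(2\pi h)^{-d/2}e^{-H(\y)/h}d\y,\qquad Z_h=\int_\OO e^{-V/h},$$
so that $\mu(\DD)=1$. Recall that $\mu$ is invariant and that, for all $T>0$,
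\begin{equation}\label{eq.rev}
(\bar Y_{T-t})_{t\le T}\text{ and }(Y_t)_{t\le T}\text{ have the same law under }\PP_\mu .
\end{equation}
The norm of $L^2(\DD,\mu)$ is $\|\cdot\|$. By \eqref{eq.rev}, $Q_t$ is a contraction of this space, with adjoint $Q_t^*f=\overline{Q_t\bar f}$. The space of bounded Borel functions on $\DD$ is $b\mathcal B(\DD)$. Constants $c,C>0$ never depend on $h$.

\begin{prop}\label{pr.qsd}
For each $h$ there are $\lambda>0$ and a bounded continuous $\varphi>0$ on $\DD$ such that $Q_t\varphi=e^{-\lambda t}\varphi$. The probability measure $\rho=\one_\DD\,\bar\varphi\,\mu/\mu(\varphi)$ satisfies $\rho Q_t=e^{-\lambda t}\rho$. With the normalization $\rho(\varphi)=1$, one has $e^{\lambda t}Q_t\to\varphi\otimes\rho$ in operator norm on $b\mathcal B(\DD)$ as $t\to\infty$. In particular $\rho$ is the unique q.s.d.
\end{prop}

This is essentially known \cite{LRR22,GNW,GLNW}; a short proof is in Section \ref{sec.pre}. By the Markov property, under $\PP_\rho$ the time $\tau$ is exponential with parameter $\lambda$ and independent of $Y_\tau$. The \emph{exit rate} through a Borel set $\Sigma\subset\partial\OO$ is
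$$k_h(\Sigma)=\lambda\,\PP_\rho[x_\tau\in\Sigma].$$

\subsubsection{Metastable domains}
We assume throughout that, for some $E>0$:
\begin{enumerate}
\item[]\textbf{[M1]} A connected component $\WW$ of $\{V<E\}$ is contained in $\OO$ and contains all the minimizers of $V$ on $\overline\OO$.
\item[]\textbf{[M2]} Every $x\in\overline\OO$ is joined to $\WW$ or to $\R^d\setminus\overline\OO$ by a continuous path on which $V<V(x)+E$.
\end{enumerate}
Thus the main well has depth at least $E$ and all other wells are shallower. The set $\widehat\WW=\{(x,v):x\in\WW,\ H(x,v)<E\}$ is open, connected and forward invariant under the flow. We introduce the open set
$$\BB=\{\y\in\DD:\ \Phi_t(\y)\in\DD\text{ for all }t\ge0,\text{ and }\Phi_t(\y)\in\widehat\WW\text{ for some }t\ge0\}.$$

\subsubsection{Gates and their orbits}
Let $\Sr$ be the set of points near which $\partial\OO$ is a $\mathcal C^2$ hypersurface with $\OO$ on one side. On $\Sr$, $\n$ is the outward unit normal and $\sigma$ is the surface measure. When $d=1$, $\sigma$ is the counting measure and tangential determinants equal $1$.

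\begin{defn}
A \emph{slope point} is a point $x\in\Sr$ with $\partial_\n V(x)>0$. A \emph{gate} is a non-degenerate local minimum $z\in\Sr$ of $V|_{\partial\OO}$ which is either a slope point, or a critical point of $V$ at which $\Hess V$ has a negative eigenvalue. In the second case $z$ is a \emph{saddle gate}. A Borel neighborhood $\Sigma$ of $z$ in $\partial\OO$ \emph{isolates} $z$ if $V>V(z)$ on $\overline\Sigma\setminus\{z\}$.
\end{defn}

At a saddle gate, $A=\Hess V(z)$ is positive definite on $\n^\perp$, where $\n=\n(z)$. Hence $A$ has one negative eigenvalue $-\omega^2$ and $d-1$ positive ones. The unit eigenvector $\e$ for $-\omega^2$ is chosen with $\e\cdot\n>0$. The equilibrium $(z,0)$ of the flow is hyperbolic, with the single unstable eigenvalue
$$a=\tfrac12\big(\sqrt{\gamma^2+4\omega^2}-\gamma\big).$$
We denote by $\Gamma_z$ the branch of its unstable manifold which starts into $\DD$. For a slope point $x$ we set $\Gamma_x=\{\Phi_t(x,0):t>0\}$. In both cases this is the trajectory of a particle released at rest.

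\begin{defn}
A slope point or saddle gate $x$ is \emph{relaxing} if $\Gamma_x\subset\BB$. It is \emph{overshooting} if $\Gamma_x\not\subset\overline\OO\times\R^d$.
\end{defn}

\subsubsection{The transmission coefficient}
At a saddle gate $z$, consider the linearized process
\begin{equation}\label{eq.lin}
d\xi_t=w_t\,dt,\qquad dw_t=-A\xi_t\,dt-\gamma w_t\,dt+\sqrt{2\gamma}\,dB_t,
\end{equation}
and put $q(\xi,w)=\PP_{(\xi,w)}[\n\cdot\xi_t<0\text{ for all }t>0]$. Let $G$ be a standard Gaussian vector of $\R^d$. Let $\Xi$ be an independent Gaussian vector of $\n^\perp$ with density proportional to $e^{-\xi\cdot A\xi/2}$. We define
\begin{equation}\label{eq.kappa}
\kappa_z=\sqrt{2\pi}\;\EE\big[(G\cdot\n)_+\,q(\Xi,-G)\big].
\end{equation}
At a gate which is a slope point we set $\kappa_z=1$.

\subsection{Main results}\label{sec.MR}
Limits are taken as $h\to0$ unless otherwise stated.

\subsubsection{Separation of time scales}
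The first result shows that the q.s.d.\ is reached long before the exit.

\begin{thm}\label{th.scale}
Assume {\rm\textbf{[M1]}} and {\rm\textbf{[M2]}}.
\begin{enumerate}
\item[\textbf{1.}] One has $\limsup h\log\lambda\le-E$, $\mu(\varphi)\to1$ and $\sup_\DD\varphi\to1$. Moreover $\varphi\to1$ uniformly on the compact subsets of $\BB$.
\item[\textbf{2.}] There are $0<E'<E''<E$ such that for $h$ small, all $t\ge t_h:=e^{E''/h}$, all $\y\in\DD$ and all Borel $f$ with $|f|\le1$,
$$\big|Q_tf(\y)-e^{-\lambda t}\varphi(\y)\rho(f)\big|\le\exp\big(-t\,e^{-E'/h}\big).$$
\end{enumerate}
\end{thm}

For $\y\in\BB$ it follows that $\PP_\y[\tau>t_h]\to1$, that $\lambda\EE_\y[\tau]\to1$, and that the law of $Y_{t_h}$ given $\tau>t_h$ is within $\exp(-e^{c/h})$ of $\rho$ in total variation. The asymptotics below, even those of exponentially unlikely exits, therefore remain true if $\PP_\rho$ is replaced by $\PP_\y[\,\cdot\mid\tau>t_h]$ in the rates attached to a gate.

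\subsubsection{The density of the exit point}

\begin{thm}\label{th.dens}
Assume {\rm\textbf{[M1]}} and {\rm\textbf{[M2]}}.
\begin{enumerate}
\item[\textbf{1.}] For every Borel set $\Sigma\subset\partial\OO$, $\limsup h\log k_h(\Sigma)\le-\inf_\Sigma V$.
\item[\textbf{2.}] There is a function $\kappa^h\ge0$ on $\Sr$, with $\sup_\Sr\kappa^h\le1+o(1)$, such that
$$k_h(dx)=\kappa^h(x)\,\sqrt{\frac h{2\pi}}\;\frac{e^{-V(x)/h}}{Z_h}\,\sigma(dx)\quad\text{on }\Sr .$$
\item[\textbf{3.}] If $x$ is a relaxing slope point, then $\kappa^h(x^h)\to1$ whenever $x^h\to x$ in $\Sr$.
\item[\textbf{4.}] If $x$ is an overshooting slope point or saddle gate, then $\kappa^h\le e^{-c/h}$ on a fixed neighborhood of $x$, for $h$ small.
\end{enumerate}
\end{thm}

With $\kappa^h=1$, the formula in Item \textbf{2} is that of transition state theory. This theory is thus asymptotically exact at every relaxing slope point.

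\subsubsection{The Eyring--Kramers law}
For a gate $z$, set
\begin{equation}\label{eq.EK}
\mathsf k_h(z)=\frac{\kappa_z}{2\pi}\;\frac{(2\pi h)^{d/2}}{Z_h}\;\frac{e^{-V(z)/h}}{\sqrt{\det\Hess (V|_{\partial\OO})(z)}} .
\end{equation}
If $V$ has a unique minimizer $m$ on $\overline\OO$ and $m$ is non-degenerate, then $(2\pi h)^{d/2}/Z_h\to\sqrt{\det\Hess V(m)}$.

\begin{thm}\label{th.EK}
Assume {\rm\textbf{[M1]}} and {\rm\textbf{[M2]}}. Let $z$ be a gate, of any height, and let $\Sigma$ isolate $z$.
\begin{enumerate}
\item[]\textbf{Case 1.} If $z$ is relaxing, then $k_h(\Sigma)=\mathsf k_h(z)\,(1+o(1))$.
\item[]\textbf{Case 2.} If $z$ is overshooting, then $\limsup h\log k_h(\Sigma)<-V(z)$.
\end{enumerate}
\end{thm}

We do not treat the remaining situations, where $\Gamma_z$ stays in $\overline\OO\times\R^d$ but grazes the boundary or never enters $\widehat\WW$.

The next result compares $\kappa_z$ with the coefficient of Kramers and Langer, $\kappa_z^{\rm K}=a\,|\n\cdot A^{-1}\n|^{1/2}$.

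\begin{thm}\label{th.kappa}
Let $z$ be a saddle gate.
\begin{enumerate}
\item[\textbf{1.}] One has $0<\kappa^{\rm K}_z<\kappa_z<1$.
\item[\textbf{2.}] If $\n=\e$, then $\kappa_z=\mathsf K(\gamma/\omega)$ for a universal function $\mathsf K$. With $\mathsf K_0(r)=\sqrt{1+r^2/4}-r/2$,
$$\mathsf K_0<\mathsf K<\min(1,2\mathsf K_0),\qquad\lim_{r\to0}\mathsf K(r)=1,\qquad\lim_{r\to\infty}r\,\mathsf K(r)=2 .$$
\item[\textbf{3.}] Assume {\rm\textbf{[M1]}} and {\rm\textbf{[M2]}}, that $z$ is relaxing and that $\Sigma$ isolates $z$. Let $\tau_\ell=\inf\{t\ge\tau:|x_t-z|\ge\ell\}$. For every small fixed $\ell>0$,
$$\lambda\,\PP_\rho[x_\tau\in\Sigma,\ x_{\tau_\ell}\notin\OO]=\frac{a}{2\pi}\;\frac{(2\pi h)^{d/2}}{Z_h}\;\frac{e^{-V(z)/h}}{\sqrt{|\det A|}}\,(1+o(1)).$$
\end{enumerate}
\end{thm}

Item \textbf{3} is the Kramers--Langer formula, gate by gate. A fraction $1-\kappa^{\rm K}_z/\kappa_z$ of the exits through $z$ falls back into $\OO$. When $\n=\e$, this fraction tends to $0$ at low friction and to the overdamped value $1/2$ at high friction. We have no closed form for $\mathsf K$.

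\subsubsection{The principal eigenvalue and basins of attraction}

\begin{cor}\label{co.1}
Let $V_*=\min_{\partial\OO}V$. Assume that $\WW=\OO\cap\{V<V_*\}$ is non-empty and connected, that {\rm\textbf{[M2]}} holds with $E=V_*$, and that the minimizers of $V$ on $\partial\OO$ are gates $z_1,\dots,z_p$. Then, for every $\gamma>0$, these gates are relaxing and
$$\lambda\sim\sum_{j=1}^p\mathsf k_h(z_j),\qquad\PP_\rho[x_\tau\in\Sigma]\sim\frac{\mathsf k_h(z)}{\sum_{j}\mathsf k_h(z_j)}$$
whenever $\Sigma$ isolates a relaxing gate $z$.
\end{cor}

\begin{cor}\label{co.2}
Let $V$ be $\mathcal C^3$ and let $\OO$ be the basin of attraction, for $\dot x=-\nabla V(x)$, of a non-degenerate local minimum $m$. Assume that $\OO$ is bounded. Let $z$ be a non-degenerate critical point of index one whose two descending gradient lines end at $m$ and at another non-degenerate local minimum. Then $z$ is a saddle gate. If $\Sigma$ isolates $z$ and $\gamma$ is large enough,
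$$k_h(\Sigma)\sim\mathsf K\Big(\frac\gamma\omega\Big)\,\frac{\omega}{2\pi}\sqrt{\frac{\det\Hess V(m)}{|\det\Hess V(z)|}}\;e^{-(V(z)-V(m))/h}.$$
If $V(z)=\min_{\partial\OO}V$, this holds for every $\gamma>0$.
\end{cor}

The condition on $\gamma$ cannot be dropped for the higher saddle points: see the example in the appendix.

\subsection{Related results}\label{sec.RR}
For the overdamped process, sharp exit rates from the q.s.d.\ were obtained by Di Ges\`u, Leli\`evre, Le Peutrec and Nectoux \cite{DLLN19} when $\partial_\n V>0$, and by Leli\`evre, Le Peutrec and Nectoux \cite{LLN} when the saddle points lie on the boundary. Both works study Witten Laplacians on smooth domains with one well, and treat the higher gates under conditions involving Agmon distances. See \cite{DLLN20} for several wells and \cite{LMN} for non-reversible elliptic diffusions. The limit $r\mathsf K(r)\to2$ agrees with the prefactor in \cite{LLN}. At slope points the overdamped prefactor is of order $h^{-1/2}$, while \eqref{eq.EK} gives one of order $1$ for a non-degenerate well.

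For the kinetic process, the rate formulas go back to Kramers \cite{Kr} and Langer \cite{La}. Formal asymptotics of the exit problem are in \cite{MSB}. Without a boundary, the small eigenvalues were computed in \cite{HHS,BLM}; see also \cite{De}. Lee, Ramil and Seo \cite{LRS} obtained the mean transition time between two wells. With an absorbing boundary, the operator was studied in \cite{Ni} and the q.s.d.\ in \cite{LRR22,GNW,GLNW}, at fixed temperature. To our knowledge, sharp asymptotics of $\lambda$ and of the exit rates were not available for the process killed outside $\OO\times\R^d$.

Several of our tools are borrowed. The coupling in Lemma \ref{le.reg} is that of Guillin and Wang \cite{GW}, and using the resulting gradient bound in place of coercivity is a known device in hypocoercivity. The path argument in Lemma \ref{le.HKS} follows Holley, Kusuoka and Stroock \cite{HKS}. Writing a rate as an equilibrium flux times a dynamical correction is the reactive flux method of chemical physics \cite{Ch,VT}. Rigorous flux identities for \eqref{eq.L} on smooth domains are in \cite{LRR22,LRR24}, and Lemma \ref{le.rice} is a Rice formula \cite{AW}. The escape from a hyperbolic point was analyzed in \cite{Ki,Ba}. The key step here is Theorem \ref{th.scale}, which controls $\varphi$ at all energies. By time reversal, an exponentially small exit rate then becomes an explicit Gibbs weight times a quantity of order one.

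\section{Proof of the main results}\label{sec.proof}

By Gronwall's lemma, $\sup_{t\le T}|Y_t-\Phi_t(Y_0)|\le C_T\sqrt h\sup_{t\le T}|B_t|$. Hence, for all $T,\epsilon>0$ and $h$ small,
\begin{equation}\label{eq.FW}
\sup_\y\PP_\y\big[\sup_{t\le T}|Y_t-\Phi_t(\y)|>\epsilon\big]\le e^{-c/h}.
\end{equation}

\subsection{Preliminary estimates and proof of Proposition \ref{pr.qsd}}\label{sec.pre}

\begin{lem}\label{le.reg}
Fix $t>0$. For bounded Borel $f$, the function $P_tf$ is Lipschitz, and
\begin{gather}
|P_tf(\y')|^2\le e^{C|\y-\y'|^2/h}P_tf^2(\y),\label{eq.harnack}\\
h|\nabla P_tf|^2\le C\big(P_tf^2-(P_tf)^2\big)\quad\text{a.e.},\label{eq.grad}\\
Q_t\one(x,v)\le e^{(C-c|v|^2)/h}.\label{eq.fast}
\end{gather}
\end{lem}

\begin{proof}
Let $Y$ start from $\y$. Let $p$ be the cubic polynomial with $(p,\dot p)(0)=\y'-\y$ and $(p,\dot p)(t)=0$. Then $Y+(p,\dot p)$ starts from $\y'$, equals $Y$ at time $t$, and solves \eqref{eq.L} driven by $B+\int_0^\cdot\beta_s\,ds$, where
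$$\sqrt{2\gamma h}\,\beta_s=\ddot p_s+\gamma\dot p_s+\nabla V(x_s+p_s)-\nabla V(x_s).$$
Since $|\beta|\le C|\y-\y'|/\sqrt h$, Girsanov's theorem gives $P_tf(\y')=\EE_\y[Mf(Y_t)]$ with $\EE M=1$ and $\EE M^2\le e^{C|\y-\y'|^2/h}$. The Cauchy--Schwarz inequality yields \eqref{eq.harnack} and
$$|P_tf(\y')-P_tf(\y)|^2\le(e^{C|\y-\y'|^2/h}-1)\Var_\y f(Y_t),$$
whence \eqref{eq.grad}. Finally, on $\{t<\tau\}$ the displacement and the force are bounded. Integrating \eqref{eq.L} gives $|v|(1-e^{-\gamma t})/\gamma\le C+\sqrt h|G'|$ on this event, for a Gaussian vector $G'$ independent of $h$. This proves \eqref{eq.fast}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr.qsd}]
We use \cite[Theorem 4.1]{GNW} with a constant weight. It says that if a bounded nonnegative kernel $Q$ on a Polish space is Feller and topologically irreducible, and if its essential spectral radius on bounded functions is less than its spectral radius $r$, then $r^{-n}Q^n\to\varphi\otimes\rho$ in operator norm. Here $\varphi>0$ is a bounded continuous eigenfunction and $\rho$ is a probability eigenmeasure with $\rho(\varphi)=1$.

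Let $\chi_R=\one_{\OO\times B(0,R)}$. By Lemma \ref{le.reg} and Ascoli's theorem, $\chi_RP_t$ is compact on $b\mathcal B(\DD)$, functions being extended by zero. A positive operator on a Banach lattice which is dominated by a compact one has a compact cube \cite{AB}. So $(\chi_RQ_t)^3$ is compact, and by \eqref{eq.fast} so is its norm limit $Q_{3t}$. The function $Q_tf$ is continuous on $\DD$, being the locally uniform limit of $P_s(Q_{t-s}f)$ as $s\to0$. Any two points of $\DD$ are joined in time $1$ by the lift $(x,\dot x)$ of a smooth path in $\OO$, so $Q_1$ is topologically irreducible by the support theorem. For a nonzero $f\in\mathcal C_c(\DD)$ with $f\ge0$, we then have $Q_1f\ge\epsilon f$ for some $\epsilon>0$, so $r>0$.

The theorem thus applies to $Q_1$. Write $r=e^{-\lambda}$; then $\lambda>0$ because $Q_1\one<1$ everywhere. As $Q_t$ commutes with $Q_1$, we have $Q_t\varphi=c(t)\varphi$ with $c$ multiplicative and bounded, so $c(t)=e^{-\lambda t}$. By \eqref{eq.rev}, $\one_\DD\bar\varphi\mu$ is a finite eigenmeasure of $Q_t$ with the same eigenvalue. It is therefore proportional to $\rho$.
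\end{proof}

\begin{lem}\label{le.hit}
For every compact $F\subset\R^d$,
$$\limsup h\log\PP_\mu[x_t\in F\text{ for some }t\in[0,1]]\le-\min_FV .$$
\end{lem}

\begin{proof}
Let $\chi\ge0$ be smooth, equal to $1$ on $F$, and compactly supported in $\{V>\min_FV-\epsilon\}$. The indicator of the event is at most $\chi(x_0)+\int_0^1|\nabla\chi(x_t)||v_t|\,dt$. Take expectations, and use stationarity and $Z_h\ge ch^{d/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{th.scale}}
Write $P=P_1$ and $Q=Q_1$. In this subsection, functions on $\DD$ (including $Qf$) are extended by zero. Set $\delta(f)=\|f\|^2-\|Qf\|^2$. For $\y\in\DD$,
$$Pf^2(\y)-Qf(\y)^2=\Var_\y\big(f(Y_1)\one_{1<\tau}\big)+\EE_\y\big[f(Y_1)^2\one_{\tau\le1}\big].$$
Hence $Pf^2-(Qf)^2$ dominates both $\frac12\Var_\y f(Y_1)$ and $(Pf-Qf)^2$. This is also true outside $\DD$. Integrating against the invariant measure $\mu$ and using \eqref{eq.grad}, we get
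\begin{equation}\label{eq.diss}
h\int_{\R^{2d}}|\nabla Pf|^2d\mu+\int_{\R^{2d}}(Pf-Qf)^2d\mu\le C\delta(f).
\end{equation}

\begin{lem}\label{le.HKS}
There are $E_1\in(0,E)$ and a set $\DD_0\subset\DD$ with $\mu(\DD_0)\to1$ such that, for $h$ small and all $f\in b\mathcal B(\DD)$,
$$\inf_{\alpha\in\R}\|Qf-\alpha\one_{\DD_0}\|^2\le e^{E_1/h}\delta(f).$$
\end{lem}

\begin{proof}
Let $g(x)$ be the average of $Pf(x,\cdot)$ under the Gaussian law of covariance $hI$, and let $\pi=Z_h^{-1}e^{-V/h}dx$. By \eqref{eq.diss}, the Gaussian Poincar\'e inequality and Jensen's inequality,
$$\|Qf-g\|^2\le C\delta(f),\qquad\mathcal E:=\int_{\R^d}|\nabla g|^2d\pi+\int_{\R^d\setminus\OO}g^2d\pi\le\frac Ch\,\delta(f).$$
Fix a minimizer $m$ and a ball $B_0=B(m,r_0)$ on which $V<E/2$. Let $\alpha$ be the Lebesgue average of $g$ on $B_0$.

By \textbf{[M1]} and \textbf{[M2]}, each $y\in\overline\OO$ is joined, by a polygonal path on which $V<V(y)+E$, to a point $y'$ which is either $m$ or outside $\overline\OO$. We take $y'=m$ when $y\in\WW$. Choose $r_y\le r_0$ so small that the supremum of $V$ over the $r_y$-neighborhood of the path is less than $\inf_{B(y,r_y)}V+E$. In the second case we also require $B(y',r_y)\cap\OO=\emptyset$. Cover $\overline\OO$ by finitely many balls $B(y,r_y)$, in such a way that those with $y'=m$ cover the minimizers.

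There is $E_0\in(E/2,E)$ such that the following bounds hold for each of these balls. Integrating $\nabla g$ along the translates of the path gives
$$\int_{B(y,r_y)}|g(x)-g(x+y'-y)|^2\,\pi(dx)\le Ce^{E_0/h}\mathcal E .$$
If $y'\notin\overline\OO$, then $\int_{B(y,r_y)}g(x+y'-y)^2\pi(dx)\le e^{E_0/h}\mathcal E$. If $y'=m$, then, since $V\ge0$ on $\OO$, the Poincar\'e inequality on $B_0$ gives
$$\int_{B(y,r_y)\cap\OO}|g(x+y'-y)-\alpha|^2\pi(dx)\le Z_h^{-1}\int_{B_0}|g-\alpha|^2dx\le Ce^{E_0/h}\mathcal E .$$
Let $\OO_0$ be the part of $\OO$ covered by the balls with $y'=m$. Summing, $\int_\OO|g-\alpha\one_{\OO_0}|^2d\pi\le Ce^{E_0/h}\mathcal E$. As $\OO_0$ is a neighborhood of the minimizers, the lemma holds with $\DD_0=\OO_0\times\R^d$ and any $E_1\in(E_0,E)$.
\end{proof}

We now prove Theorem \ref{th.scale} in four steps. Fix any $E_2\in(E_1,E)$ and let $N=\lceil e^{E_2/h}\rceil$. Let $\Pi$ be the orthogonal projection of $L^2(\DD,\mu)$ onto the constants.

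\medskip\noindent\textbf{Step 1.} We show that $Q^N-\Pi\to0$ in operator norm. A path from $\WW$ to $\partial\OO$ meets $\partial\WW$, where $V=E$. By stationarity and Lemma \ref{le.hit}, uniformly in $n\le N$,
$$\|Q^n\one-\one\|^2\le\PP_\mu[Y_0\in\DD,\tau\le N]\le\mu\big((\OO\setminus\WW)\times\R^d\big)+Ne^{-(E-o(1))/h}\to0 .$$
The same holds for $Q^*$. Let $f$ be bounded with $\|f\|=1$. Since $\sum_{k<N}\delta(Q^kf)\le1$, there is $k<N$ with $\delta(Q^kf)\le1/N$. By Lemma \ref{le.HKS}, $Q^{k+1}f=\alpha\one+o(1)$ in $L^2$, with $|\alpha|\le2$ and uniformly in $f$. Applying $Q^{N-k-1}$ gives $Q^Nf=\alpha\one+o(1)$. Finally $\alpha=\langle f,(Q^*)^N\one\rangle+o(1)=\langle f,\one\rangle+o(1)$.

\medskip\noindent\textbf{Step 2.} We identify the spectrum of $Q^N$ near $1$. By Step 1, the spectrum of $Q^N$ on $L^2$ lies within $o(1)$ of $\{0,1\}$, and its resolvent is uniformly bounded on the circles of radius $1/4$ about $0$ and $1$. The Riesz projection $\Pi_h$ for the second circle satisfies $\|\Pi_h-\Pi\|\to0$, so it has rank one. Integration over the first circle gives $\|Q^{jN}(1-\Pi_h)\|\le C4^{-j}$. Consequently
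\begin{equation}\label{eq.L2}
\|Q_t(1-\Pi_h)\|\le Ce^{-t/N},\qquad t\ge0 .
\end{equation}
The norms of $Q^n$ on $L^\infty(\mu)$ and, by \eqref{eq.rev}, on $L^1(\mu)$ are at most $\sup Q^n\one$. By interpolation and Proposition \ref{pr.qsd}, the spectral radius of $Q^N$ on $L^2$ is at most $e^{-\lambda N}$. This number is an eigenvalue, so it is the one near $1$. Hence $\lambda N\to0$. Since $E_2<E$ is arbitrary, $\limsup h\log\lambda\le-E$.

The ranges of $\Pi_h$ and $\Pi_h^*$ are spanned by $\varphi$ and $\bar\varphi$, so $\Pi_hf=\rho(f)\varphi$. In particular $\|\varphi-\one\|=\|(\Pi_h-\Pi)\one\|\to0$ and $\mu(\varphi)\to1$.

\medskip\noindent\textbf{Step 3.} We pass to uniform bounds. Integrating \eqref{eq.harnack} against $\mu$ over a ball of radius $\sqrt h$ gives $|Qf(x,v)|\le e^{C(1+|v|^2)/h}\|f\|$ on $\DD$. A weighted geometric mean of this bound and \eqref{eq.fast} gives, for some $\vartheta\in(0,1)$ independent of $h$,
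$$\|Qf\|_\infty\le e^{C/h}\|f\|^\vartheta\|f\|_\infty^{1-\vartheta}.$$
Taking $f=\varphi$ shows that $\|\varphi\|_\infty\le e^{C/h}$. Now let $|f|\le1$ and $r_t=Q_tf-e^{-\lambda t}\rho(f)\varphi$. Then $\|r_t\|_\infty\le e^{C/h}$ and $r_{t+1}=Qr_t$. With \eqref{eq.L2} we obtain $\|r_{t+1}\|_\infty\le e^{C/h}e^{-\vartheta t/N}$. This proves Item \textbf{2} for any $E_2<E'<E''<E$. Taking $f=\one$ and $t=t_h$, and using $\lambda t_h\to0$, we get $\sup\varphi\le1+o(1)$. Also $\sup\varphi\ge\rho(\varphi)=1$.

\medskip\noindent\textbf{Step 4.} We show that $\varphi\to1$ on the compact subsets of $\BB$. First let $K\subset\widehat\WW$ be compact. We may assume that $K$ is a neighborhood of $\{\y\in\DD:H(\y)=0\}$, so that $\mu(K)\to1$. Choose a connected finite union $U$ of open balls with $K\subset U$ and $\overline U\subset\widehat\WW$. We have $\delta(\varphi)\le C\lambda$ and $\sup_UH<E$. So \eqref{eq.diss} gives $\int_U|\nabla P\varphi|^2d\y\le e^{-c/h}$. By the Poincar\'e inequality on $U$, there are numbers $\alpha_h$ with
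$$\int_U|P\varphi-\alpha_h|^2d\y\le Ce^{-c/h}.$$
Since $P\varphi$ is $Ch^{-1/2}$-Lipschitz by \eqref{eq.grad}, it follows that $\sup_K|P\varphi-\alpha_h|\to0$. By \eqref{eq.FW}, $|P\varphi-e^{-\lambda}\varphi|\le2\PP_\y[\tau\le1]\to0$ uniformly on $K$. As $\|\varphi-\one\|\to0$, we conclude that $\alpha_h\to1$ and that $\varphi\to1$ uniformly on $K$.

Now let $K\subset\BB$ be compact. There is $T$ with $\Phi_T(K)\subset\widehat\WW$, and up to time $T$ the orbits from $K$ stay in a compact subset of $\DD$. The claim follows from \eqref{eq.FW}, $\varphi\ge Q_T\varphi$ and Step 3. \qed

\subsection{An exact formula for the exit law}
Near a point of $\Sr$ we write $\OO=\{\psi<0\}$. In suitable orthonormal coordinates we take $\psi(x)=x^{(d)}-\psi_0(x^{(1)},\dots,x^{(d-1)})$, where $\psi_0$ is $\mathcal C^2$ on $\R^{d-1}$ with bounded first and second derivatives.

We use Bulinskaya's lemma \cite[Proposition 1.20]{AW}: a real process with $\mathcal C^1$ paths, whose one-dimensional densities are bounded locally uniformly in time, has a.s.\ no zero at which its derivative vanishes. It applies to $\psi(x_t)$ under $\PP_\mu$. Hence all visits to $\Sr$ are transversal, a.e.\ under $\PP_\mu$ and thus a.s.\ under $\PP_\rho$.

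Define the flux measure on $\Sr\times\R^d$ by
$$\nu(d\y)=Z_h^{-1}(2\pi h)^{-d/2}\,|v\cdot\n(x)|\,e^{-H(\y)/h}\,\sigma(dx)\,dv .$$
For $0<t<T$, let $\PP^{t,\y}$ be the law of a path on $[0,T]$ for which $(Y_{t+s})_s$ and $(\bar Y_{t-s})_s$ are independent solutions of \eqref{eq.L} started from $\y$ and $\bar\y$. By \eqref{eq.rev} and the Markov property, this is the conditional law of $\PP_\mu$ given $Y_t=\y$. It is weakly continuous in $\y$.

\begin{lem}\label{le.rice}
For every Borel $F\ge0$ on $(0,T)\times\mathcal C([0,T],\R^{2d})$,
$$\EE_\mu\Big[\sum_{t\in(0,T):\,x_t\in\Sr}F(t,Y)\Big]=\int_0^Tdt\int\nu(d\y)\,\EE^{t,\y}[F(t,Y)].$$
\end{lem}

\begin{proof}
It is enough to prove this with $\{\psi=0\}$ in place of $\Sr$. Put $\psi'_t=\nabla\psi(x_t)\cdot v_t$. Both sides are measures carried by $\{\psi'_t\neq0\}$. So we may take $F$ bounded, continuous, and vanishing unless $t\in[\epsilon,T-\epsilon]$ and $|\psi'_t|\ge\epsilon$, for some $\epsilon>0$.

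The sum $S(u)=\sum_{t:\psi(x_t)=u}F(t,Y)$ is then continuous in $u$, by the inverse function theorem. By Rolle's theorem, $\psi'$ vanishes between any two times in this sum. Hence $\sup_uS(u)\le\|F\|_\infty(1+N_\epsilon)$, where $N_\epsilon$ counts the passages of $|\psi'|$ from $0$ to $\epsilon$. The process $\psi'$ is a continuous semimartingale with integrable variation and square integrable martingale part. So $N_\epsilon$ is integrable, by the upcrossing inequality. The area formula gives
$$\frac1{2r}\int_{-r}^rS(u)\,du=\frac1{2r}\int_0^TF(t,Y)\,|\psi'_t|\,\one_{|\psi(x_t)|<r}\,dt .$$
Take expectations and let $r\to0$. On the left we use dominated convergence. On the right we condition on $Y_t$ and use the coarea formula.
\end{proof}

If $x\in\Sr$ and $v\cdot\n(x)<0$, then $\tau>0$ a.s.\ under $\PP_\y$, $\y=(x,v)$. We extend $\varphi$ to such incoming points by
\begin{equation}\label{eq.ext}
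\varphi(\y)=e^{\lambda t}\,\EE_\y[\varphi(Y_t)\one_{t<\tau}].
\end{equation}
By the Markov property this does not depend on $t>0$. Letting $t\to0$ shows that $\varphi(\y)\le\sup_\DD\varphi$. At all other points outside $\DD$ we set $\varphi=0$.

Apply Lemma \ref{le.rice} with $T=1$ and $F(t,Y)=\varphi(\bar Y_0)\,g(Y_t)\,\one_{\{x_s\in\OO\ \forall s<t\}}$, where $g\ge0$ is carried by $\{x\in\Sr,\ v\cdot\n>0\}$. Using \eqref{eq.ext}, we find
$$\mu(\varphi)\,\EE_\rho[g(Y_\tau)\one_{\tau<1}]=\int_0^1e^{-\lambda t}dt\int g(\y)\varphi(\bar\y)\,\nu(d\y).$$
The left side equals $\mu(\varphi)(1-e^{-\lambda})\EE_\rho[g(Y_\tau)]$. Therefore
\begin{equation}\label{eq.flux}
\lambda\,\PP_\rho[Y_\tau\in d\y]=\frac{\varphi(\bar\y)}{\mu(\varphi)}\,\one_{v\cdot\n>0}\,\nu(d\y)\quad\text{on }\Sr\times\R^d .
\end{equation}

\subsection{The eigenfunction near the boundary}
In view of \eqref{eq.flux}, we need the limit of $\varphi$ at incoming points with velocity of order $\sqrt h$.

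\subsubsection{Relaxing slope points}

\begin{lem}\label{le.slope}
Let $x$ be a relaxing slope point. If $x^h\to x$ in $\Sr$ and $w\cdot\n(x)<0$, then $\varphi(x^h,\sqrt hw)\to1$.
\end{lem}

\begin{proof}
Drive the processes started from $(x^h,\sqrt hw)$ by the same Brownian motion. They converge a.s., locally uniformly in time, to $\Phi_t(x,0)$. Since $\nabla\psi(x)\cdot\nabla V(x)>0$, there are deterministic $t_0,c>0$ such that a.s., for $h$ small, $\nabla\psi(x_t)\cdot(\nabla V(x_s)+\gamma v_s)\ge c$ for all $s,t\le t_0$. Integrating the equation for $v$ then gives
$$\frac d{dt}\psi(x_t)\le\sqrt h\,\nabla\psi(x_t)\cdot(w+\sqrt{2\gamma}B_t)-ct,\qquad t\le t_0 .$$
There is a random $t_1>0$ such that, for $h$ small, the first term is negative on $[0,t_1]$. On $[t_1,t_0]$ the second term dominates for $h$ small. So a.s.\ $\tau>t_0$ for $h$ small, and $Y_{t_0}\to\Phi_{t_0}(x,0)\in\BB$. We conclude with \eqref{eq.ext} and Theorem \ref{th.scale}.
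\end{proof}

\subsubsection{Escape from a saddle gate}
Let $z$ be a saddle gate and use the variable $\eta=\y-(z,0)$. The drift of \eqref{eq.L} is $J\eta+R(\eta)$, where $J$ is the drift matrix of \eqref{eq.lin} and $R(\eta)=o(|\eta|)$. Write $\eta=u\,(\e,a\e)+s$, with $s$ in the stable space of $J$. We use a Euclidean norm such that $|\eta|^2=u^2+|s|^2$ and $\langle Js,s\rangle\le-c|s|^2$. Introduce the cones
$$\mathscr C^\pm_\theta(\delta)=\{0<\pm u\le\delta,\ |s|\le\theta|u|\}.$$
Since $\e\cdot\n>0$, we can fix $\theta\in(0,1)$, then $\epsilon_0=a\theta/4$, then $\delta_0>0$ with the following properties. Positions are in $\OO$ on $\mathscr C^-_{4\theta}(2\delta_0)$ and outside $\overline\OO$ on $\mathscr C^+_{4\theta}(2\delta_0)$. On both sets, $|x-z|\ge|u|/2$ and $|R(\eta)|\le\epsilon_0|u|/4$. Let $\Gamma_z^0\subset\Gamma_z$ be the initial arc consisting of the points whose backward orbit stays in $\mathscr C^-_{4\theta}(\delta_0)$.

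\begin{lem}\label{le.cone}
\textbf{1.} Let $\mathscr G\supset\Gamma^0_z$ be open. For $\delta$ small, every orbit from $\mathscr C^-_{4\theta}(2\delta)$ meets $\mathscr G$ before leaving $\mathscr C^-_{4\theta}(\delta_0)$.

\textbf{2.} Let $\delta\le\delta_0$. Started in $\mathscr C^\pm_\theta(\delta)$ with $|u|\ge M\sqrt h$, the process reaches the compact set $\mathscr K^\pm_\delta=\mathscr C^\pm_{4\theta}(2\delta)\cap\{|u|\ge\delta/2\}$ before leaving $\mathscr C^\pm_{4\theta}(2\delta)$ with probability at least $1-\epsilon(M)$. Here $\epsilon(M)$ does not depend on $h$ and tends to $0$ as $M\to\infty$.
\end{lem}

\begin{proof}
If a $\mathcal C^1$ curve satisfies $u\neq0$ and $|\dot\eta-J\eta|\le\epsilon_0|u|$, then
\begin{equation}\label{eq.cone}
\frac{d|u|}{dt}\ge\frac a2|u|\qquad\text{and, where }s\ne0,\qquad\frac{d|s|}{dt}\le\epsilon_0|u|<\theta\frac{d|u|}{dt}.
\end{equation}
It therefore cannot leave a cone of aperture $\theta$ or $4\theta$ through the lateral boundary.

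In particular, an orbit from $\mathscr C^-_{4\theta}(2\delta)$ stays in $\mathscr C^-_{4\theta}(\delta_0)$ until $u=-\delta_0$. The time this takes tends to infinity as $\delta\to0$. Any limit of the arrival points thus has its whole backward orbit in $\mathscr C^-_{4\theta}(\delta_0)$. By \eqref{eq.cone} this backward orbit tends to $0$, so the limit point is in $\Gamma_z^0$. Item \textbf{1} follows by compactness.

For Item \textbf{2}, let $dN_t=-N_t\,dt+(0,\sqrt{2\gamma}\,dB_t)$ with $N_0=0$. The variable $N^*=\sup_te^{-at/4}|N_t|$ is a.s.\ finite. The curve $\tilde\eta=\eta-\sqrt hN$ is $\mathcal C^1$, and
$$\dot{\tilde\eta}-J\tilde\eta=R(\eta)+\sqrt h\,(J+1)N .$$
Suppose that $N^*\le c_1M$, where $c_1$ is a small constant. As long as $\tilde\eta\in\mathscr C^\pm_\theta(\delta)$ and $|\tilde u|\ge M\sqrt h\,e^{at/4}$, we have $\sqrt h|N|\le c_1|\tilde u|$. Then $\eta\in\mathscr C^\pm_{4\theta}(2\delta)$, $|\tilde u|/2\le|u|\le2|\tilde u|$, and $|\dot{\tilde\eta}-J\tilde\eta|\le\epsilon_0|\tilde u|$. By \eqref{eq.cone}, both conditions persist until $|\tilde u|=\delta$, which happens in finite time. So we may take $\epsilon(M)=\PP[N^*>c_1M]$.
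\end{proof}

We now describe the linear process \eqref{eq.lin}. Put $b=a+\gamma$, so that $ab=\omega^2$. The quantity $U_t=\e\cdot(w_t+b\xi_t)$, which is $a+b$ times the coordinate $u$, solves $dU=aU\,dt+\sqrt{2\gamma}\,\e\cdot dB$. Hence $e^{-at}U_t$ converges a.s.\ to a Gaussian variable $U_\infty$ of mean $U_0$ and variance $\gamma/a$. The stable component is $o(e^{at})$ a.s. Thus $\n\cdot\xi_t\to\pm\infty$ according to the sign of $U_\infty$, and
\begin{equation}\label{eq.p}
\mathsf p(\xi,w):=\PP_{(\xi,w)}[\n\cdot\xi_t\to+\infty]=\mathcal N\big(\sqrt{a/\gamma}\;\e\cdot(w+b\xi)\big),
\end{equation}
where $\mathcal N$ is the standard normal distribution function. By Bulinskaya's lemma, the zeros of $\n\cdot\xi_t$ in $(0,\infty)$ are a.s.\ simple.

\begin{lem}\label{le.saddle}
Let $x^h\in\Sr$ with $(x^h-z)/\sqrt h\to\xi\in\n^\perp$.
\begin{enumerate}
\item[\textbf{1.}] If $z$ is relaxing and $w\cdot\n<0$, then $\varphi(x^h,\sqrt hw)\to q(\xi,w)$.
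\item[\textbf{2.}] Let $0<\ell\le\delta_0/4$ and $w\in\R^d$. Started from $(x^h,\sqrt hw)$, the position first leaves $B(z,\ell)$ at a point outside $\OO$ with a probability tending to $\mathsf p(\xi,w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Use one Brownian motion for all $h$. By Gronwall's lemma, $\eta_t/\sqrt h\to(\xi_t,w_t)$ a.s., locally uniformly in $t$. So $\psi(x_t)/\sqrt h\to|\nabla\psi(z)|\,\n\cdot\xi_t$ in $\mathcal C^1([0,T])$. If $w\cdot\n<0$, all the zeros of the limit are simple, and therefore
$$\one_{T<\tau}\to\one_{\mathcal A_T}\ \text{ a.s.},\qquad\mathcal A_T=\{\n\cdot\xi_t<0\text{ for all }t\in(0,T]\}.$$
By \eqref{eq.ext} and Theorem \ref{th.scale}, $\limsup\varphi(x^h,\sqrt hw)\le\PP[\mathcal A_T]$. This decreases to $q(\xi,w)$ as $T\to\infty$.

For the lower bound, Lemma \ref{le.cone} with $\mathscr G=\BB$ gives $\delta$ such that $\mathscr K^-_\delta\subset\BB$. So $\varphi\to1$ uniformly on $\mathscr K^-_\delta$. The process $\varphi(Y_t)\one_{t<\tau}$ is a nonnegative supermartingale. By optional stopping and Item \textbf{2} of Lemma \ref{le.cone},
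$$\varphi\ge1-\epsilon(M)-o(1)\quad\text{on }\mathscr C^-_\theta(\delta)\cap\{|u|\ge M\sqrt h\}.$$
Let $\mathcal G^\pm_{T,M}$ be the event that the linear process satisfies $\pm u>M$ and $|s|<\theta|u|$ at time $T$. Its indicator tends a.s.\ to that of $\{\pm U_\infty>0\}$ as $T\to\infty$. By \eqref{eq.ext} and Fatou's lemma,
$$\liminf\varphi(x^h,\sqrt hw)\ge(1-\epsilon(M))\,\PP[\mathcal A_T\cap\mathcal G^-_{T,M}].$$
Let $T\to\infty$ and then $M\to\infty$. This proves Item \textbf{1}.

On $\mathcal G^\pm_{T,M}$ and for $h$ small, the position stays in $B(z,\ell)$ up to time $T$. By Lemma \ref{le.cone} with $\delta=\delta_0$, it then leaves this ball while the process is in $\mathscr C^\pm_{4\theta}(2\delta_0)$, with conditional probability at least $1-\epsilon(M)$. The same limits give the lower bounds $\mathsf p$ and $1-\mathsf p$ for the two complementary events. This proves Item \textbf{2}.
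\end{proof}

\subsubsection{Overshooting points}

\begin{lem}\label{le.over}
If $x$ is an overshooting slope point or saddle gate, then $\varphi\le e^{-c/h}$ on a neighborhood of $(x,0)$, for $h$ small.
\end{lem}

\begin{proof}
Let $\mathscr E$ be the open set of points whose forward orbit is not contained in $\overline\OO\times\R^d$. For fixed $T$ and $h$ small, $\varphi(\y)\le2\PP_\y[T<\tau]$. By \eqref{eq.FW}, $\varphi\le e^{-c/h}$ on each compact subset of $\mathscr E$. This settles the case of slope points.

Let $x=z$ be a saddle gate, so that $\Gamma^0_z\subset\mathscr E$. Consider the box $\mathscr U=\{|u|<\delta,\ |s|<\theta\delta\}$ with $\delta$ small. By Lemma \ref{le.cone}, its faces $\{|u|=\delta\}$ lie in $\mathscr E$. On the face $\{|s|=\theta\delta\}$ the flow strictly decreases $|s|$. Hence a point of $\overline{\mathscr U}$ either belongs to $\mathscr E$, or has an orbit which stays in $\mathscr U$ for $t>0$. In the second case the orbit converges to the hyperbolic equilibrium $(z,0)$.

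By compactness, $\overline{\mathscr U}=F_1\cup F_2$ with $F_1,F_2$ compact, $\Phi_1(F_1)\subset\mathscr U$ and $F_2\subset\mathscr E$. So there is $c_0>0$ such that $\PP_\y[Y_1\notin\mathscr U]\le e^{-c_0/h}$ on $F_1$ and $\varphi\le e^{-c_0/h}$ on $F_2$. Let $\varphi^*=\sup_{\mathscr U}\varphi$ and $n\ge1$. Stop the martingale $e^{\lambda k}\varphi(Y_k)\one_{k<\tau}$ at the first integer $k$ such that $Y_k\notin F_1\cap\mathscr U$ or $k=n$. We get
\begin{equation}\label{eq.star}
\varphi^*\le e^{\lambda n}\Big(\varphi^*\sup_{\y\in\mathscr U}\PP_\y[n<\tau]+(2n+1)e^{-c_0/h}\Big).
\end{equation}

Let $r>0$. By compactness there is $n$ such that, before time $n-1$, every orbit from $\overline{\mathscr U}$ leaves $\overline\OO\times\R^d$ or enters $\{|\eta|<r\}$. By \eqref{eq.FW}, the process does the same with probability at least $1/2$ for $h$ small. For $\y$ in $\{|\eta|\le r\}$, \eqref{eq.harnack} gives
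$$e^{Cr^2/h}\,\PP_\y[x_1\notin\OO]\ge\PP_{(z,0)}[x_1\notin\OO]^2 .$$
The right side tends to $1/4$ by linearization. Hence $\PP_\y[\tau\le n]\ge e^{-Cr^2/h}/10$ on $\mathscr U$. Choose $r$ with $Cr^2<\min(c_0,E)/2$. Then $\lambda n=o(e^{-Cr^2/h})$, and \eqref{eq.star} gives $\varphi^*\le Ce^{-c_0/(2h)}$.
\end{proof}

\subsection{Proofs of Theorems \ref{th.dens} and \ref{th.EK}}

\begin{proof}[Proof of Theorem \ref{th.dens}]
By Theorem \ref{th.scale}, $\rho\le2\mu$ for $h$ small. Thus
$$(1-e^{-\lambda})\,\PP_\rho[x_\tau\in\Sigma]\le2\,\PP_\mu[x_t\in\overline\Sigma\text{ for some }t\le1],$$
and Item \textbf{1} follows from Lemma \ref{le.hit}. Integrating \eqref{eq.flux} in $v$ gives Item \textbf{2}, with
\begin{equation}\label{eq.kh}
\kappa^h(x)=\frac{\sqrt{2\pi}}{\mu(\varphi)}\,\EE\big[(G\cdot\n(x))_+\,\varphi(x,-\sqrt hG)\big]\le\frac{\sup\varphi}{\mu(\varphi)} .
\end{equation}
Item \textbf{3} follows from Lemma \ref{le.slope} and dominated convergence. Item \textbf{4} follows from Lemma \ref{le.over}, since for each $\epsilon>0$ the event $\{\sqrt h|G|>\epsilon\}$ contributes at most $e^{-c/h}$ to \eqref{eq.kh}.
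\end{proof}

\begin{proof}[Proof of Theorem \ref{th.EK}]
Let $\Sigma'\subset\Sigma\cap\Sr$ be a small open neighborhood of $z$ in $\partial\OO$. By Item \textbf{1} of Theorem \ref{th.dens}, $k_h(\Sigma\setminus\Sigma')\le e^{-(V(z)+c)/h}$. Recall that $ch^{d/2}\le Z_h\le|\OO|$. Case \textbf{2} now follows from Items \textbf{2} and \textbf{4}.

In Case \textbf{1}, write $\Sigma'$ as a graph over the tangent plane, and let $x^h(\xi)$ be the point above $z+\sqrt h\xi$, for $\xi\in\n^\perp$. Put $A'=\Hess(V|_{\partial\OO})(z)$. Then $(V(x^h(\xi))-V(z))/h$ is at least $c|\xi|^2$ and tends to $\xi\cdot A'\xi/2$. At a slope point, $\kappa^h(x^h(\xi))\to1$. At a saddle gate, $A'$ is the restriction of the form $A$ to $\n^\perp$, and \eqref{eq.kh} and Lemma \ref{le.saddle} give
$$\kappa^h(x^h(\xi))\to\sqrt{2\pi}\,\EE[(G\cdot\n)_+\,q(\xi,-G)].$$
In both cases, by dominated convergence,
$$k_h(\Sigma')=\sqrt{\frac h{2\pi}}\;\frac{(2\pi h)^{(d-1)/2}}{\sqrt{\det A'}}\;\frac{e^{-V(z)/h}}{Z_h}\,(\kappa_z+o(1)).$$
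This is the result, because $\kappa_z>0$ by Steps 1--3 below, which concern only the linear process.
\end{proof}

\subsection{Proof of Theorem \ref{th.kappa}}
Write $\zeta=(\xi,w)$ and $\bar\zeta=(\xi,-w)$. Let $\nu_*$ be the finite measure on $\n^\perp\times\R^d$ defined by $\nu_*(g)=\sqrt{2\pi}\,\EE[|G\cdot\n|\,g(\Xi,G)]$. Let $\varsigma(\zeta)$ be the sign of $w\cdot\n$. Thus $\kappa_z=\int_{\varsigma=1}q(\bar\zeta)\,\nu_*(d\zeta)$. The theorem rests on the identities
\begin{equation}\label{eq.id}
\int_{\varsigma=1}q(\bar\zeta)\,\mathsf p(\zeta)\,\nu_*(d\zeta)=\nu_*(\varsigma\mathsf p)=\kappa_z^{\rm K}.
\end{equation}

\medskip\noindent\textbf{Step 1.} We prove the first identity. Let $T_1$ be the first positive zero of $\n\cdot\xi_t$, and let $\mathcal Tg(\zeta)=\EE_\zeta[g(\zeta_{T_1})\one_{T_1<\infty}]$. Lemma \ref{le.rice} holds for \eqref{eq.lin} and the hyperplane $\n^\perp$, although the Gibbs measure is now infinite. Indeed, if $F$ vanishes on the paths which leave a ball, we may change the potential outside that ball, and monotone convergence gives the general case. The flux measure is proportional to $\nu_*$.

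For $g\ge0$, sum $g(\zeta_t)$ over the pairs $s<t$ of consecutive zeros in $(0,T)$. Applying Lemma \ref{le.rice} once at $s$ and once at $t$, we get
$$\int\EE_\zeta\big[(T-T_1)_+\,g(\zeta_{T_1})\big]\,\nu_*(d\zeta)=\int g(\zeta)\,\EE_{\bar\zeta}\big[(T-T_1)_+\big]\,\nu_*(d\zeta).$$
Divide by $T$ and let $T\to\infty$. This gives
$$\nu_*=\nu_*\mathcal T+\nu_0,\qquad\nu_0(d\zeta)=\PP_{\bar\zeta}[T_1=\infty]\,\nu_*(d\zeta).$$
The number of zeros is a.s.\ finite and $\nu_*$ is finite, so the mass of $\nu_*\mathcal T^j$ tends to $0$. Hence $\nu_*=\sum_{j\ge0}\nu_0\mathcal T^j$, and by the strong Markov property
$$\nu_*(\varsigma\mathsf p)=\int\EE_\zeta\Big[\one_{U_\infty>0}\sum_{t\ge0:\,\n\cdot\xi_t=0}\varsigma(\zeta_t)\Big]\,\nu_0(d\zeta).$$
The signs in the sum alternate, and the last one is $+1$ on $\{U_\infty>0\}$. On that event the sum is therefore $1$ if $\varsigma(\zeta)=1$ and $0$ otherwise. Since $\nu_0(d\zeta)=q(\bar\zeta)\nu_*(d\zeta)$ on $\{\varsigma=1\}$, the first identity follows.

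\medskip\noindent\textbf{Step 2.} We prove the second identity. We have
\begin{equation}\label{eq.det}
\det A'=(\n\cdot A^{-1}\n)\det A,
\end{equation}
so $\n\cdot A^{-1}\n<0$. The covariance of $\Xi$ is $A^{-1}-A^{-1}\n\otimes A^{-1}\n/(\n\cdot A^{-1}\n)$. Hence $\sigma_0^2=\Var(\e\cdot\Xi)$ satisfies
$$1+\omega^2\sigma_0^2=\frac{(\e\cdot\n)^2}{\omega^2\,|\n\cdot A^{-1}\n|}.$$
By \eqref{eq.p} and a Gaussian integration by parts in $G$,
\begin{align*}
\nu_*(\varsigma\mathsf p)&=\sqrt{2\pi}\,(\e\cdot\n)\sqrt{a/\gamma}\;\EE\Big[\mathcal N'\big(\sqrt{a/\gamma}\;\e\cdot(G+b\,\Xi)\big)\Big]\\
&=\frac{\e\cdot\n}{\sqrt{\gamma/a+1+b^2\sigma_0^2}}=\sqrt{\frac ab}\,\frac{\e\cdot\n}{\sqrt{1+\omega^2\sigma_0^2}}=a\,|\n\cdot A^{-1}\n|^{1/2}.
\end{align*}

\medskip\noindent\textbf{Step 3.} We prove Items \textbf{1} and \textbf{2}. Since $\mathsf p<1$, \eqref{eq.id} gives $\kappa_z>\kappa_z^{\rm K}>0$. Since $\n\cdot\xi_1$ is a non-degenerate Gaussian variable, $q<1$ and so $\kappa_z<1$.

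Assume that $\n=\e$. After the time change $t\mapsto\omega t$, the pair $(\omega\,\e\cdot\xi,\e\cdot w)$ solves an autonomous equation whose only parameter is $r=\gamma/\omega$. So $q(\xi,-w)=q_r(\e\cdot w)$ for $\xi\in\n^\perp$, for some function $q_r$. Also $\kappa_z^{\rm K}=a/\omega=\mathsf K_0(r)$. Formulas \eqref{eq.kappa} and \eqref{eq.id} become
$$\mathsf K(r)=\int_0^\infty ye^{-y^2/2}q_r(y)\,dy,\qquad\mathsf K_0(r)=\int_0^\infty ye^{-y^2/2}q_r(y)\,\mathcal N\big(y\sqrt{a/\gamma}\big)\,dy .$$
As $\mathcal N>1/2$ on $(0,\infty)$, we get $\mathsf K<2\mathsf K_0\le2/r$. Using $a/\gamma\le r^{-2}$ and the Cauchy--Schwarz inequality,
$$0<\mathsf K_0(r)-\tfrac12\mathsf K(r)\le\frac Cr\int_0^\infty y^2e^{-y^2/2}q_r(y)\,dy\le\frac Cr\sqrt{\mathsf K(r)}\le Cr^{-3/2}.$$
The two limits follow, because $\mathsf K_0(0)=1$ and $r\mathsf K_0(r)\to1$ as $r\to\infty$.

\medskip\noindent\textbf{Step 4.} We prove Item \textbf{3}. Apply the strong Markov property at $\tau$ and repeat the proof of Theorem \ref{th.EK}, starting from \eqref{eq.flux}. By Item \textbf{2} of Lemma \ref{le.saddle}, the limiting integrand acquires the factor $\mathsf p(\zeta)$. By \eqref{eq.id}, this replaces $\kappa_z$ with $\kappa_z^{\rm K}$ in \eqref{eq.EK}. Finally $\kappa_z^{\rm K}/\sqrt{\det A'}=a/\sqrt{|\det A|}$ by \eqref{eq.det}. \qed

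\bigskip
\begin{center}\textbf{Appendix: on relaxing and overshooting gates}\end{center}
\medskip

\noindent\textbf{The lowest gates: proof of Corollary \ref{co.1}.}
The set $\WW$ is open and closed in $\{V<V_*\}$, so \textbf{[M1]} holds with $E=V_*$. The orbit $\Gamma_{z_j}$ starts into $\DD$, and $H<V_*$ along it. Its position therefore never meets $\partial\OO$, and $\Gamma_{z_j}\subset\widehat\WW$. So $z_j$ is relaxing. Now $\lambda=k_h(\partial\OO)$. Apply Theorem \ref{th.EK} near each $z_j$, and Item \textbf{1} of Theorem \ref{th.dens} to the rest of $\partial\OO$. \qed

\medskip\noindent\textbf{Large friction.}

\begin{prop}\label{pr.large}
Let $z$ be a saddle gate. Assume that the descending gradient line which leaves $z$ in the direction $-\e$ stays in $\OO$ and enters $\WW$. Then $z$ is relaxing for all large $\gamma$.
\end{prop}

\begin{proof}
Let $L=\sup|\Hess V|$ and take $\gamma$ so large that $\epsilon:=5L/\gamma^2\le1$. Along $\Gamma_z$ put $g=\nabla V(x)$ and $p=\gamma v+g$. Then $\dot p=-\gamma p+\dot g$ and $|\dot g|\le L|v|$. As $t\to-\infty$, $|p|/|g|\to a^2/\omega^2<\epsilon$. At a time when $|p|=\epsilon|g|$ we have $g\ne0$ and $|v|\le2|g|/\gamma$, so
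$$\frac d{dt}(|p|-\epsilon|g|)\le(-\gamma\epsilon+4L/\gamma)|g|<0 .$$
Hence $|p|\le\epsilon|g|$ on all of $\Gamma_z$. In the time variable $t/\gamma$, the position thus satisfies $|\dot x+\nabla V(x)|\le\epsilon|\nabla V(x)|$.

Write $x-z=u\e+s$ with $s\perp\e$. Fix $\theta$ and then $\delta$ small, independently of $\gamma$, so that the cone $\{0<-u\le\delta,\ |s|\le\theta|u|\}$ lies in $\OO$. The curve starts in this cone. For $\epsilon$ small, the computation \eqref{eq.cone}, with $-A$ and $\omega^2$ in place of $J$ and $a$, shows that it stays there until $u=-\delta$. Take this instant as the time origin. By Ascoli's theorem, as $\gamma\to\infty$ the curves have locally uniform subsequential limits. Each limit is a gradient line whose past lies in the cone, hence is the line in the statement. So for large $\gamma$ the position stays in $\OO$ until it reaches a fixed compact subset of $\WW$, with $|v|\le C/\gamma$. The orbit is then in $\widehat\WW$.
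\end{proof}

\noindent\textbf{Basins of attraction: proof of Corollary \ref{co.2}.}
Every point of $\OO$ descends to $m$ along a gradient line. It follows that $V>V(m)$ on $\overline\OO\setminus\{m\}$ and that $\WW=\OO\cap\{V<V_*\}$ is connected, where $V_*=\min_{\partial\OO}V$. So \textbf{[M1]} holds with $E=V_*$. So does \textbf{[M2]}, since a point of $\overline\OO$ is joined to a point of $\OO$ by an arbitrarily short segment.

The local stable manifold of $z$ for the gradient flow is a $\mathcal C^2$ hypersurface with normal $\e$ at $z$. Points near $z$ on either side of it follow the corresponding descending line, and so belong to the corresponding basin. This hypersurface thus coincides with $\partial\OO$ near $z$. Hence $z$ is a saddle gate with $\n=\e$ and $\det A'=|\det A|/\omega^2$. It is relaxing for large $\gamma$ by Proposition \ref{pr.large}. If $V(z)=V_*$, it is relaxing for all $\gamma$, as in the proof of Corollary \ref{co.1}. Theorems \ref{th.EK} and \ref{th.kappa} give the formula. \qed

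\medskip\noindent\textbf{An example of overshooting.}
Let $d=1$ and $\OO=(z_1,z_2)$, where $z_1$ and $z_2$ are non-degenerate local maxima with $V(z_1)<V(z_2)$. Assume that the only critical point in $\OO$ is a minimum $m$, with $V(m)=0$. Along $\Gamma_{z_2}$ the particle moves to the left at least until it reaches $m$. While it moves to the left in $\OO$, it loses the energy $\gamma\int|v|\,|dx|\le\gamma(z_2-z_1)\sqrt{2V(z_2)}$. Therefore, if
$$\gamma<\frac{V(z_2)-V(z_1)}{(z_2-z_1)\sqrt{2V(z_2)}},$$
it reaches $z_1$ with a nonzero velocity, and $z_2$ is overshooting. By Theorem \ref{th.EK}, the exit rate through $z_2$ is then exponentially smaller than $e^{-V(z_2)/h}$, whereas for large $\gamma$ it obeys the Eyring--Kramers law.

\end{document}
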